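\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dconc}{d_{\mathrm{conc}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A dimension-free precompactness theorem]{Samplings and observables of
Riemannian manifolds. A dimension-free precompactness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
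Gromov's precompactness theorem requires a lower bound on the Ricci curvature
and upper bounds on the diameter and the dimension. We show that in the
concentration topology the bound on the dimension can be dropped. Every sequence
of closed Riemannian manifolds with a uniform lower Ricci bound and bounded
diameter has a subsequence that concentrates to a complete separable metric
measure space. The sampling limit of the subsequence is given by a Lipschitz
kernel on the same space. The main tool is a construction of measure preserving
random curves whose energy is controlled by the entropy of the heat kernel. In
nonnegative curvature it also shows that the mean square distance equals, up to
universal constants, the time integral of this entropy, and it gives a
dimension-free Poincar\'e inequality for maps into arbitrary metric spaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and preliminaries}

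\subsection{Metric measure spaces}
An mm-space is a complete separable metric space with a Borel probability measure
of full support. As in \cite{El}, we write $\chi$ for the set of isomorphism
classes of mm-spaces of diameter at most one. A parametrization of $X\in\chi$ is
a measure preserving map from $[0,1]$ to $X$. Gromov \cite{Gro} defined two
metrics on $\chi$.

The {\it box distance} $\square(X,Y)$ is the infimum of those $\e$ for which $X$
and $Y$ can be parametrized so that the pulled back distance functions differ by
at most $\e$ on $A\times A$, for some $A\subset[0,1]$ of measure at least $1-\e$.

The {\it observable distance} $\dconc(X,Y)$ is the infimum, over all
parametrizations, of the Hausdorff distance between the pull-backs of $\Lip_1(X)$
and $\Lip_1(Y)$. Here $\Lip_1$ is the set of real $1$-Lipschitz functions, and two
functions are at distance at most $\e$ if they differ by at most $\e$ outside a
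set of measure at most $\e$. If $\dconc(X_n,Y)\to0$, then $X_n$ is said to
{\it concentrate} to $Y$.

We will use three standard facts. For the first two see
\cite[Chapters 4 and 5]{Sh}, for the third see \cite[Lemma 5.8]{GPW} and \cite{Lo}.
\begin{itemize}
\item[(F1)] The space $(\chi,\square)$ is complete, and $\dconc\leq\square$.
\item[(F2)] A family $\cF\subset\chi$ is $\square$-precompact if and only if for
every $\e>0$ there is an $N$ such that each $X\in\cF$ contains $N$ Borel sets of
diameter at most $\e$ whose union has measure at least $1-\e$.
\item[(F3)] If $\square(X_n,Y)\to0$, then the spaces $X_n$ and $Y$ embed
isometrically into one complete separable metric space in such a way that the
measures converge weakly.
\end{itemize}

\subsection{Samplings and observables}
A sequence $X_n\in\chi$ {\it converges in sampling} if, for each $r$, the distance
matrix of $r$ independent random points of $X_n$ converges in law. The limits form
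Gromov's compactification $\overline{\chi}$. Elek \cite{El} represented its points
by quantum metric measure spaces (qmm-spaces), in which the distance between two
points is a random variable. He extended the observable diameter and the
separation distance to $\overline{\chi}$. These extensions are only semi-continuous,
since samplings do not determine the behaviour of Lipschitz functions.

Lipschitz functions are governed by $\dconc$, but this metric is not complete.
The additional points of its completion are called {\it ideal} mm-spaces
\cite[Chapter 7]{Sh}. Gigli, Suzuki and Vincini \cite{GSV} recently realized them
as extended metric measure spaces, in which no set of full measure is separable.
Thus in both theories one has to leave the category of mm-spaces in order to find
limits. We show that for Riemannian manifolds with a lower Ricci bound both limits
live on one ordinary mm-space.

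\subsection{Ricci curvature in unbounded dimension}
By a {\it weighted manifold} we mean a closed connected smooth Riemannian manifold
$M$ of positive dimension, together with a probability measure
$\mu=e^{-V}\mathrm{vol}$, where $V$ is smooth. We set $\Ric_\mu=\Ric+\Hess V$. For
the normalized volume this is the Ricci tensor. For $K\geq0$, let
$\cR_K\subset\chi$ be the set of weighted manifolds {\it of all dimensions} with
$\Ric_\mu\geq-K$ and diameter at most one. Other diameter bounds reduce to this
one by scaling.

By Gromov's precompactness theorem, the unweighted members of $\cR_K$ of a fixed
dimension form a $\square$-precompact set. The round spheres show that this fails
if the dimension is not bounded. Our main result is the following.

\begin{theorem}\label{main}
For every $K\geq0$, every sequence in $\cR_K$ has a subsequence that concentrates
to an mm-space $Y\in\chi$.
\end{theorem}

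The space $Y$ carries the sampling limit as well.

\begin{theorem}\label{sampling}
The subsequence $\{M_n\}$ in Theorem \ref{main} can be chosen so that the following
holds. There is a symmetric function $\rho:Y\times Y\to[0,1]$ with $\rho\geq d_Y$,
which is $1$-Lipschitz in each variable and satisfies the triangle inequality, such
that for every $r$
$$\big(d_{M_n}(x_i,x_j)\big)_{1\leq i<j\leq r}\longrightarrow
\big(\rho(y_i,y_j)\big)_{1\leq i<j\leq r}\quad\mbox{in law.}$$
Here the $x_i$ are independent random points of $M_n$, and the $y_i$ are independent
random points of $Y$.
\end{theorem}

In the language of \cite{El}, the limit qmm-space is $Y\times[0,1]$, and the
distance of two distinct points $(y,u)$, $(y',u')$ is the point mass at
$\rho(y,y')$. So the limit has two distance functions: $\rho$ describes the
samplings and $d_Y$ describes the observables.

\begin{example}
Let $N$ be a fixed closed manifold of diameter at most $1/2$, and let $S^n$ be the
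round sphere of diameter $1/2$. For the Riemannian products $N\times S^n$ we get
$Y=N$ and $\rho=(d_N^2+1/16)^{1/2}$. Finite products of circles with square summable
lengths show that $Y$ can be infinite dimensional.
\end{example}

\begin{example}
The cubes $[0,1]^n$ with the maximum metric have diameter one and nonnegative Ricci
curvature in the sense of Lott, Sturm and Villani. They carry $n$ independent
uniformly distributed $1$-Lipschitz functions, so no subsequence is
$\dconc$-Cauchy. Hence Theorem \ref{main} depends on the metric being Riemannian.
\end{example}

\begin{example}\label{ideal}
This is a bounded version of \cite[Example 7.36]{Sh}. Equip
$S^1\times S^2\times\dots\times S^n$ with the maximum metric, each factor having
diameter one. Since $\lambda_1(S^n)\to\infty$, the sequence is $\dconc$-Cauchy. A limit
in $\chi$ would map to each of these products by a measure preserving $1$-Lipschitz
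map. This is impossible, as the balls of radius $1/2$ in the $n$-th product have
measure $2^{-n}$. So a diameter bound and a discrete limit spectrum do not rule
out ideal limits.
\end{example}

Concentration under a lower Ricci bound was studied by Funano and Shioya \cite{FS},
who proved the stability of the curvature-dimension condition (see also \cite{KOS}).
Ozawa and Yokota \cite{OY} proved the stability of the $\mathrm{RCD}$ condition, and
Gigli and Vincini \cite{GV} proved the convergence of the heat flows. All these
theorems assume that the sequence concentrates to an mm-space. By Theorem
\ref{main}, in $\cR_K$ this always holds along a subsequence. In particular, $Y$ is
an $\mathrm{RCD}(-K,\infty)$ space.

The existence of a $\dconc$-Cauchy subsequence is the easy part of Theorem
\ref{main}. It can be deduced from Wang's Harnack inequality \cite{Wa} and the
spectral compactness criterion of \cite[Chapter 7]{Sh}. The new assertion is that
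the limit is never ideal.

\subsection{The entropy of the heat kernel}
Let $p_t(x,y)$ be the kernel, with respect to $\mu$, of the semigroup $P_t=e^{tL}$,
where $L=\Delta-\langle\nabla V,\nabla\rangle$. We define
$$H(t)=H_M(t)=\int\!\!\int p_t(x,y)\log p_t(x,y)\,d\mu(x)\,d\mu(y)\,.$$
This invariant decides when concentration can be improved to convergence in the box
metric.

\begin{theorem}\label{box}
A family $\cF\subset\cR_K$ is $\square$-precompact if and only if
$$\lim_{t\to0}\,\sup_{M\in\cF}\int_0^tH_M(u)\,du=0\,.$$
\end{theorem}

The {\it energy} of a random absolutely continuous curve
$\gamma=(\gamma^\theta)_{0\leq\theta\leq1}$ in $M$ is
$$\cE(\gamma)=\E\int_0^1|\dot\gamma^\theta|^2\,d\theta\,.$$

\begin{theorem}\label{formula}
Let $M$ be a weighted manifold with $\Ric_\mu\geq0$, of any dimension and diameter.
Let $\sigma^2=\int\!\!\int d(x,y)^2\,d\mu(x)\,d\mu(y)$. Then
$$2\int_0^\infty H(t)\,dt\leq\sigma^2\leq320\int_0^\infty H(t)\,dt\,.$$
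Moreover, there is a random curve $\gamma$ such that every $\gamma^\theta$ has law
$\mu$, the endpoints are independent, and $\cE(\gamma)\leq160\,\sigma^2$.
Consequently, every Lipschitz map $f$ from $M$ to a metric space $Z$ satisfies
$$\int\!\!\int d_Z(f(x),f(y))\,d\mu(x)\,d\mu(y)\leq
13\,\sigma\,\|\lip f\|_{L^2(\mu)}\,,$$
where $\lip f$ is the pointwise Lipschitz constant.
\end{theorem}

For the Gaussian measure such a curve is given by the rotation of Maurey and Pisier
\cite{Pi}. In general, it is a generalized incompressible flow in the sense of
Brenier \cite{Br}. Its existence is a dimension-free $L^2$ counterpart of the segment
inequality of Cheeger and Colding \cite{CC}, whose constant is exponential in the
dimension.

Let us describe the proof. During the time interval $[t,2t]$, the heat kernel measure
of a typical point moves a Wasserstein distance of order at most $\sqrt{tH(t)}$. The
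diameter bounds the sum of the {\it squares} of these numbers over the dyadic scales.
It does not bound their sum, so the triangle inequality is not enough. We need to move
on all scales at once, with orthogonal velocities. For this we write a random point as
the end of a Markov chain, and deform the chain until it becomes independent of that
point. In one pass, each level of the chain forgets one random message. The next pass
shifts the messages by one level, and the costs of the passes decay geometrically.

Several ingredients are borrowed. The basic step adapts the argument by which Otto
and Villani \cite{OV} derived a transport inequality from the logarithmic Sobolev
inequality. Coupling a Markov chain level by level goes back to Marton \cite{Ma}. The
decay of the costs is a form of the pinning lemma of Montanari \cite{Mo} and of
Raghavendra and Tan \cite{RT}. The smoothed metrics of Section \ref{limits} are a
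variant of those of Gigli and Mantegazza \cite{GM}. Our construction uses smoothness,
and we do not claim the theorems for all $\mathrm{RCD}(-K,\infty)$ spaces.

\section{On the heat semigroup and mutual information}

From now on, $M$ is a weighted manifold with $\Ric_\mu\geq-K$, where $K\geq0$. The
bound on the diameter is not used before Section \ref{limits}. The kernel $p_t$ is
smooth, positive and symmetric. We write $P_t\delta_x$ for the measure
$p_t(x,\cdot)\mu$, and $\dv$ for the divergence with respect to $\mu$, so that
$L=\dv\nabla$. For a probability measure $\nu=f\mu$, let $\Ent(\nu)=\int f\log f\,d\mu$.

We recall the known inequalities that we need. For smooth $f$,
\begin{equation}\label{grad}
|\nabla P_tf|^2\leq e^{2Kt}P_t(|\nabla f|^2)\,.
\end{equation}
Let $\beta=P_t\delta_x$ and $\kappa=te^{2Kt}$. Then
\begin{equation}\label{lsi}
\Var_\beta(f)\leq2\kappa\int|\nabla f|^2\,d\beta\,,\qquad
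\int f\log f\,d\beta\leq\kappa\int\frac{|\nabla f|^2}{f}\,d\beta\,,
\end{equation}
where in the second inequality $f>0$ and $\int f\,d\beta=1$. See
\cite[Theorems 4.7.2 and 5.5.2]{BGL}. Wang's Harnack inequality
(\cite{Wa}, \cite[Theorem 5.6.1]{BGL}) implies
\begin{equation}\label{harnack}
(P_tf(x))^2\leq P_t(f^2)(y)\,\exp\Big(\frac{e^{2Kt}d(x,y)^2}{2t}\Big)\,.
\end{equation}
Finally, let $W_2$ be the quadratic Wasserstein distance and let $\Ent(\nu)<\infty$.
The evolution variational inequality \cite{DS,AGS} states that for almost every $t>0$
$$\frac{d}{dt}W_2^2(P_t\delta_x,\nu)-KW_2^2(P_t\delta_x,\nu)\leq
2\Ent(\nu)-2\Ent(P_t\delta_x)\,.$$
Multiplying by $e^{-Kt}$ and integrating, we get
\begin{equation}\label{evi}
2\int_0^te^{-Ku}\big(\Ent(P_u\delta_x)-\Ent(\nu)\big)\,du\leq\int d(x,y)^2\,d\nu(y)\,.
\end{equation}
Take $\nu=\mu$ and integrate over $x$. This gives
\begin{equation}\label{budget}
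2\int_0^\infty e^{-Ku}H(u)\,du\leq\int\!\!\int d(x,y)^2\,d\mu(x)\,d\mu(y)\,.
\end{equation}

We also use, without further comment, that linear elliptic and parabolic equations with
smooth data on a closed manifold have smooth solutions, which depend smoothly on
parameters.

\begin{lemma}\label{velocity}
Let $h>0$. There is a smooth family of linear maps $A(x,y):T_xM\to T_yM$ with the
following property. Let $c$ be a smooth curve in $M$, and put
$q_\theta=p_h(c^\theta,\cdot)$ and $w_\theta=A(c^\theta,\cdot)\dot c^\theta$. Then
$$\partial_\theta q_\theta+\dv(q_\theta w_\theta)=0\,,\qquad
\int|w_\theta|^2q_\theta\,d\mu\leq e^{2Kh}|\dot c^\theta|^2\,.$$
\end{lemma}
\begin{proof}
Let $\xi\in T_xM$ and $q=p_h(x,\cdot)$. The derivative $\partial_\xi q$ with respect
to $x$ has integral zero. Hence $-\dv(q\nabla\phi)=\partial_\xi q$ has a unique
solution $\phi$ of mean zero. Define $A(x,y)\xi=\nabla\phi(y)$. The first claim is the
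equation itself. By (\ref{grad}),
$$\int|\nabla\phi|^2q\,d\mu=\int\phi\,\partial_\xi q\,d\mu
=\langle\nabla P_h\phi(x),\xi\rangle
\leq e^{Kh}|\xi|\Big(\int|\nabla\phi|^2q\,d\mu\Big)^{1/2},$$
and the second claim follows.
\end{proof}

We denote by $I(U;W\mid C)$ the mutual information of the random variables $U$ and $W$
given $C$. Our random variables will take values in closed manifolds (a single point
is allowed) and have smooth positive joint densities, so these numbers are finite.
Mutual information is nonnegative and symmetric, and it satisfies the {\it chain rule}
$$I(U,U';W\mid C)=I(U;W\mid C)+I(U';W\mid U,C)\,.$$
If $U'$ and $W$ are conditionally independent given $(U,C)$, for instance if $U'$ is a
function of $(U,C)$, then we have the {\it data processing inequality}
$$I(U';W\mid C)\leq I(U;W\mid C)\,.$$
If $x$ has law $\mu$ and the law of $y$ given $x$ is $P_t\delta_x$, then $I(x;y)=H(t)$.
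In particular, $H$ is positive and nonincreasing.

\section{Forgetting a message}

\subsection{One step}
Suppose that a random point has to follow a moving heat kernel measure. The next lemma
shows that on the way it can become independent of a given message $b$, and that the
energies of the two tasks add up.

\begin{lemma}\label{step}
Let $h,\e>0$ and let $c:[0,1]\to M$ be a smooth curve. Let $B$ be a closed manifold.
Let $(z,b)$ be a random point of $M\times B$ with a smooth positive density, such that
$z$ has law $P_h\delta_{c^0}$. Then there are diffeomorphisms $\Phi_b^\theta$ of $M$,
smooth in $(\theta,b)\in[0,1]\times B$, with $\Phi^0_b=\mathrm{id}$, such that the
random curve $z^\theta=\Phi^\theta_b(z)$ has the following properties.
\begin{itemize}
\item[(i)] For every $\theta$, the law of $z^\theta$ is $P_h\delta_{c^\theta}$.
\item[(ii)] The point $z^1$ is independent of $b$.
\item[(iii)] $\cE\big((z^\theta)_\theta\big)\leq
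e^{2Kh}\big(\cE(c)+4h\,I(z;b)\big)+\e$.
\end{itemize}
If $c$ and the density of $(z,b)$ depend smoothly on a parameter in a closed manifold,
then $\Phi$ can be chosen to depend smoothly on it.
\end{lemma}
\begin{proof}
Let $q_\theta$ and $w_\theta$ be as in Lemma \ref{velocity}. Set
$$\beta_\theta=q_\theta\mu\,,\qquad L_\theta f=q_\theta^{-1}\dv(q_\theta\nabla f)\,,
\qquad\kappa=he^{2Kh}\,,\qquad r(\theta)=\frac{2\kappa}{1-\theta}\,.$$
We write $\E_b$ for the average over the law of $b$. Let $f^0_b$ be the density, with
respect to $\beta_0$, of the law of $z$ given $b$. Then $\E_bf_b^0=1$, and
$f^0_b\geq\alpha$ for some $0<\alpha\leq1$. For $0\leq\theta<1$, let $f=f_b^\theta$
solve the linear parabolic equation
\begin{equation}\label{pde}
\partial_\theta f+\langle w_\theta,\nabla f\rangle=r(\theta)L_\theta f\,.
\end{equation}
By the maximum principle $f\geq\alpha$. The coefficients do not depend on $b$, so by
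uniqueness
\begin{equation}\label{meanone}
\E_bf_b^\theta=1\quad\mbox{for all }\theta<1\,.
\end{equation}

Let $\Psi$ be a smooth function on $(0,\infty)$. By Lemma \ref{velocity} and (\ref{pde}),
\begin{equation}\label{dissip}
\frac{d}{d\theta}\int\Psi(f)\,d\beta_\theta
=\int\Psi'(f)\big(\partial_\theta f+\langle w_\theta,\nabla f\rangle\big)\,d\beta_\theta
=-r\int\Psi''(f)|\nabla f|^2\,d\beta_\theta\,.
\end{equation}
In particular $\int f\,d\beta_\theta=1$. Define
$$J(\theta)=\E_b\int f\log f\,d\beta_\theta\,,\quad
F(\theta)=\E_b\int\frac{|\nabla f|^2}{f}\,d\beta_\theta\,,\quad
D(\theta)=\E_b\int(f-1)^2\,d\beta_\theta\,.$$
Then $J(0)=I(z;b)$. By (\ref{dissip}) and (\ref{lsi}), we have
$J'=-rF\leq-2J/(1-\theta)$ and $D'\leq-2D/(1-\theta)$. Therefore
\begin{equation}\label{decay}
J(\theta)\leq(1-\theta)^2J(0)\,,\qquad D(\theta)\leq(1-\theta)^2D(0)\,.
\end{equation}
Since $rJ\to0$ as $\theta\to1$, integration by parts gives
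\begin{equation}\label{action}
\int_0^1r^2F\,d\theta=-\int_0^1rJ'\,d\theta=r(0)J(0)+\int_0^1r'J\,d\theta
\leq4\kappa\,I(z;b)\,.
\end{equation}

Next we remove the singularity at $\theta=1$. Let $0<\eta<1/2$. Choose a smooth
function $\zeta:[0,1]\to[0,1]$ such that $\zeta=1$ on $[0,1-2\eta]$, $\zeta=0$ on
$[1-\eta,1]$ and $|\zeta'|\leq2/\eta$. Let $\psi=\psi^\theta_b$ be the solution of
$-L_\theta\psi=f-1$ with $\int\psi\,d\beta_\theta=0$. By (\ref{lsi}),
\begin{equation}\label{poisson}
\int|\nabla\psi|^2\,d\beta_\theta\leq2\kappa\int(f-1)^2\,d\beta_\theta\,.
\end{equation}
Define
$$g=1+\zeta(f-1)\,,\qquad v=\frac{\zeta'\nabla\psi-\zeta r\nabla f}{g}\,.$$
Both are smooth for $0\leq\theta\leq1$, and $g\geq\max(\alpha,\zeta f)$. By (\ref{pde}),
$$\partial_\theta g+\langle w_\theta,\nabla g\rangle
=\zeta'(f-1)+\zeta rL_\theta f=-q_\theta^{-1}\dv(q_\theta gv)\,.$$
Together with Lemma \ref{velocity}, this shows that
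$\partial_\theta(gq_\theta)+\dv\big(gq_\theta(w_\theta+v)\big)=0$.

Let $\Phi_b^\theta$ be the flow of the vector field $w_\theta+v_b^\theta$. Then the law
of $z^\theta$ given $b$ is $g_b^\theta\beta_\theta$. By (\ref{meanone}) we have
$\E_bg=1$, which is (i). At $\theta=1$ we have $g=1$, which is (ii).

By (\ref{meanone}) and linearity, $\E_b\nabla f=\E_b\nabla\psi=0$. Hence $\E_b(gv)=0$
at every point of $M$. Since $w_\theta$ does not depend on $b$, the mixed term in the
energy vanishes:
$$\E|\dot z^\theta|^2=\E_b\int|w_\theta+v|^2g\,d\beta_\theta
=\int|w_\theta|^2\,d\beta_\theta+\E_b\int|v|^2g\,d\beta_\theta\,.$$
The first term is at most $e^{2Kh}|\dot c^\theta|^2$. For the second, we apply the
triangle inequality to the two parts of $v$. For the part containing $\nabla f$, we use
$\zeta^2/g\leq1/f$ and (\ref{action}). For the part containing $\nabla\psi$, we use
$g\geq\alpha$, (\ref{poisson}) and (\ref{decay}). We obtain
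$$\Big(\int_0^1\E_b\int|v|^2g\,d\beta_\theta\,d\theta\Big)^{1/2}\leq
\big(4\kappa\,I(z;b)\big)^{1/2}+\Big(\frac{32\,\kappa\,\eta\,D(0)}{\alpha}\Big)^{1/2}.$$
Thus (iii) holds if $\eta$ is small. If there is a parameter, then by compactness one
$\eta$ works for all its values, and each step of the construction is smooth in it.
\end{proof}

\subsection{Markov chains}
Fix $h_1,\dots,h_k>0$ and let $T=h_1+\dots+h_k$. We use the notation
$z_{<j}=(z_0,\dots,z_{j-1})$ and $z_{\leq j}=(z_0,\dots,z_j)$, and likewise for other
sequences. Let $(z,b)=(z_0,\dots,z_k,b_0,\dots,b_k)$ be a random tuple, where
$z_j\in M$ and $b_j$ lies in a closed manifold $B_j$. We call it {\it admissible} if it
has a smooth positive density and, for $1\leq j\leq k$, the law of $z_j$ given
$(z_{<j},b_{<j})$ is $P_{h_j}\delta_{z_{j-1}}$. Thus the message $b_j$ may depend on the
first $j$ steps of the chain, but it tells nothing about the later steps.

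\begin{proposition}\label{pass}
Let $(z,b)$ be admissible and let $\e>0$. Then there are random curves $z_j^\theta$,
$0\leq j\leq k$, with $z_j^0=z_j$ and $z_0^\theta=z_0$, such that the following hold.
\begin{itemize}
\item[(a)] The point $z_j^\theta$ is a smooth function of $(\theta,z_{\leq j},b_{\leq j})$.
\item[(b)] For every $\theta$, the tuple $(z^\theta,b)$ is admissible.
\item[(c)] For $j\geq1$, the law of $z_j^1$ given $(z^1_{<j},b_{\leq j})$ is
$P_{h_j}\delta_{z^1_{j-1}}$.
\item[(d)] The energy of the last curve $(z_k^\theta)_\theta$ is at most
$$4e^{2KT}\sum_{j=1}^kh_j\,I(z_j;b_j\mid z_{<j},b_{<j})+\e\,.$$
\end{itemize}
\end{proposition}
\begin{proof}
We construct the curves by induction on $j$. Condition on $(z_{<j},b_{<j})$. Then the
curve $c^\theta=z^\theta_{j-1}$ is fixed, and $z_j$ has law $P_{h_j}\delta_{c^0}$. The
pair $(z_j,b_j)$ has a smooth positive conditional density. These data depend smoothly
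on the condition. Let $z_j^\theta$ be the curve given by Lemma \ref{step}, with $\e$
replaced by $\e'=\e e^{-2KT}/k$. Then (a) holds.

The point $z_j^\theta$ depends on $z_j$ through a diffeomorphism. So
$(z,b)\mapsto(z^\theta,b)$ is a triangular diffeomorphism, and $(z^\theta,b)$ has a
smooth positive density. For the same reason, conditioning on $(z_{<j},b_{<j})$ is the
same as conditioning on $(z^\theta_{<j},b_{<j})$. Hence (b) and (c) follow from parts
(i) and (ii) of Lemma \ref{step}.

Let $\cE_j$ be the energy of the $j$-th curve. Then $\cE_0=0$. Averaging (iii) over the
condition, we get
$$\cE_j\leq e^{2Kh_j}\big(\cE_{j-1}+4h_j\,I(z_j;b_j\mid z_{<j},b_{<j})\big)+\e'\,.$$
This implies (d).
\end{proof}

\section{Random curves}

\subsection{Twins}\label{twins}
We keep $h_1,\dots,h_k$ and fix one more number $h_{k+1}>0$. Let $z_0,\dots,z_{k+1}$ be
the Markov chain in which $z_0$ has law $\mu$ and $z_j$ is drawn from
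$P_{h_j}\delta_{z_{j-1}}$. Then each $z_j$ has law $\mu$, and
$I(z_j;z_{j+1})=H(h_{j+1})$.

We want the chain $(z_0,\dots,z_k)$ to forget the point $z_{k+1}$. If this were the only
message, the levels would have to forget it one after the other. We add auxiliary
messages, so that most of the work is done on all levels at the same time.

For $1\leq i\leq k-1$, draw a {\it twin} $z'_{i+1}$ of $z_{i+1}$ from
$P_{h_{i+1}}\delta_{z_i}$, conditionally independently of everything else given $z_i$.
For a set $S\subset\{1,\dots,k-1\}$ we define messages $a_1,a_2,\dots$ as follows. Let
$a_i=z'_{i+1}$ if $i\in S$, let $a_k=z_{k+1}$, and let $a_i$ take values in a one-point
space for all other $i$. For $0\leq m\leq k-1$ put
$$Q_m=\sum_{j=1}^{k-m}h_j\,I(z_{\leq j};a_{j+m}\mid a_{<j+m})\,,\qquad
\Sigma=\sum_{j=1}^kh_jH(h_{j+1})\,.$$

\begin{lemma}\label{pinning}
There is a set $S$ for which
$\sum_{m=0}^{k-1}\sqrt{Q_m}\leq(3+\sqrt2)\sqrt{\Sigma}$.
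\end{lemma}
\begin{proof}
All mutual informations are computed for a fixed $S$. We write $\E_S$ for the average
over all subsets $S$ of $\{1,\dots,k-1\}$. Fix $1\leq j\leq k$ and let $U=z_{\leq j}$. By
the chain rule and data processing,
\begin{equation}\label{first}
I(U;a_j\mid a_{<j})\leq I(U,a_{<j};a_j)\leq I(z_j;a_j)\leq H(h_{j+1})\,.
\end{equation}
For $j<i\leq k$ define $R_i=I(U;z_i\mid a_{<i})$. This number depends only on
$S\cap\{1,\dots,i-1\}$. Given $z_i$, the message $a_i$ is independent of $(U,a_{<i})$.
Hence
\begin{equation}\label{second}
I(U;a_i\mid a_{<i})\leq R_i\,.
\end{equation}
As in (\ref{first}), if $j<k$ then
$$R_{j+1}\leq I(U,a_{\leq j};z_{j+1})\leq I(z_j;z_{j+1})=H(h_{j+1})\,.$$

Now let $j<i<k$ and fix $S\cap\{1,\dots,i-1\}$. The twins $z_{i+1}$ and $z'_{i+1}$ have
the same joint law with $(U,a_{<i})$. Therefore
$$R_{i+1}=\begin{cases}
I(U;z'_{i+1}\mid a_{<i})&\mbox{if }i\notin S,\\
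I(U;z_{i+1}\mid z'_{i+1},a_{<i})&\mbox{if }i\in S.
\end{cases}$$
By the chain rule, the sum of these two values is $I(U;z_{i+1},z'_{i+1}\mid a_{<i})$. By
data processing, this is at most $R_i$. So $\E_SR_{i+1}\leq\frac12\E_SR_i$, and
$$\E_SR_{j+m}\leq2^{1-m}H(h_{j+1})\quad\mbox{for }1\leq m\leq k-j\,.$$
By (\ref{first}) and (\ref{second}), we get $\E_SQ_0\leq\Sigma$ and
$\E_SQ_m\leq2^{1-m}\Sigma$ for $m\geq1$. By Jensen's inequality,
$$\E_S\sum_{m=0}^{k-1}\sqrt{Q_m}\leq\Big(1+\sum_{m\geq1}2^{(1-m)/2}\Big)\sqrt\Sigma
=(3+\sqrt2)\sqrt\Sigma\,.$$
Hence some $S$ satisfies the inequality.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{curve}
Let $t>0$ and $s=2^{-k}t$, where $k\geq1$ is an integer. Then there are a random point $x$
of law $\mu$ and a piecewise smooth random curve $\gamma$ with the following properties.
\begin{itemize}
\item Every $\gamma^\theta$ has law $\mu$.
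\item Given $x$, the law of $\gamma^0$ is $P_s\delta_x$ and the law of $\gamma^1$ is
$P_t\delta_x$.
\item $\displaystyle\cE(\gamma)\leq320\,e^{Kt}\int_{s/8}^{t/8}H(u)\,du$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $h_j=2^{-j-1}t$ for $1\leq j\leq k$, and let $h_{k+1}=s$. Then $2T+s=t$. Consider the
chain and the messages of Subsection \ref{twins}, with $S$ as in Lemma \ref{pinning}. Let
$x=a_k=z_{k+1}$. For $m\geq0$ define the shifted messages
$$b^{(m)}_0=(a_1,\dots,a_m)\,,\qquad b_j^{(m)}=a_{j+m}\quad(1\leq j\leq k)\,.$$
We construct tuples $z^{(m)}=(z_0^{(m)},\dots,z_k^{(m)})$, $0\leq m\leq k$, with
$z^{(m)}_0=z_0$, such that
\begin{itemize}
\item[(A)] $(z^{(m)},b^{(m)})$ is admissible;
\item[(B)] for each $j$, $z^{(m)}_{\leq j}$ is a function of $(z_{\leq j},a_{<j+m})$.
\end{itemize}
Let $z^{(0)}=(z_0,\dots,z_k)$. For $1\leq j\leq k$, the messages $a_{<j}$ consist of twins
drawn from points of $z_{<j}$. So they do not affect the law of $z_j$ given $z_{<j}$, and
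(A) holds. Property (B) is trivial.

Suppose that $z^{(m)}$ is given and $m<k$. Apply Proposition \ref{pass} to
$(z^{(m)},b^{(m)})$, and let $z^{(m+1)}$ be the tuple obtained at $\theta=1$. Then (b) and
(c) give (A) for $m+1$, and (a) gives (B) for $m+1$. Let $\gamma_m$ be the last of the
curves provided by the proposition. It joins $z_k^{(m)}$ to $z_k^{(m+1)}$. By (b), every
$\gamma_m^\theta$ has law $\mu$. By the chain rule, (B) and data processing,
$$I(z_j^{(m)};a_{j+m}\mid z^{(m)}_{<j},a_{<j+m})
\leq I(z^{(m)}_{\leq j};a_{j+m}\mid a_{<j+m})
\leq I(z_{\leq j};a_{j+m}\mid a_{<j+m})\,.$$
These terms vanish if $j+m>k$. Hence by (d),
$$\cE(\gamma_m)\leq E_m:=4e^{2KT}Q_m+\e\,.$$

Let $\gamma$ be the concatenation of $\gamma_0,\dots,\gamma_{k-1}$, in which the time given
to $\gamma_m$ is proportional to $\sqrt{E_m}$. Then $\cE(\gamma)\leq(\sum_m\sqrt{E_m})^2$. We
have $\Sigma>0$, $2T\leq t$ and $4(3+\sqrt2)^2<80$. So for small $\e$, Lemma \ref{pinning}
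gives $\cE(\gamma)\leq80e^{Kt}\Sigma$. Since $h_{j+1}\geq h_j/2$ and $H$ is nonincreasing,
$$\Sigma\leq\sum_{j=1}^kh_jH(h_j/2)\leq4\sum_{j=1}^k\int_{h_j/4}^{h_j/2}H(u)\,du
=4\int_{s/8}^{t/8}H(u)\,du\,.$$
This proves the bound on the energy.

It remains to identify the endpoints. By the symmetry of the heat kernel, the laws of
$\gamma^0=z_k$ and of $z_0$ given $x$ are $P_s\delta_x$ and $P_{T+s}\delta_x$, respectively.
Property (A) for $m=k$ says that, given $z_0$ and all the messages, $z^{(k)}$ is a Markov
chain with kernels $P_{h_1},\dots,P_{h_k}$. So the law of $\gamma^1=z_k^{(k)}$ given
$(z_0,x)$ is $P_T\delta_{z_0}$. Therefore its law given $x$ is
$P_{2T+s}\delta_x=P_t\delta_x$.
\end{proof}

It will be essential that the integral in Proposition \ref{curve} does not involve the times
below $s/8$.

\subsection{The proof of Theorem \ref{formula}}
Let $K=0$. The inequality $2\int_0^\infty H\leq\sigma^2$ is (\ref{budget}). Apply Proposition
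\ref{curve} with $t=2^n$ and $s=2^{-n}$. We get random points $x_n$ and random curves
$\gamma_n$ of energy at most $320\int_0^\infty H$.

The functional $c\mapsto\int_0^1|\dot c^\theta|^2\,d\theta$ is lower semi-continuous on
$C([0,1],M)$, and its sublevel sets are compact. Hence a subsequence of $\{\gamma_n\}$
converges in law to a random curve $\gamma$. Every $\gamma^\theta$ has law $\mu$, and
$$\cE(\gamma)\leq320\int_0^\infty H(u)\,du\leq160\,\sigma^2\,.$$
As $n\to\infty$, the law of $(x_n,\gamma_n^1)$ tends to $\mu\times\mu$, and
$d(x_n,\gamma_n^0)\to0$ in probability. So $\gamma^0$ and $\gamma^1$ are independent. It
follows that
$$\sigma^2=\E\,d(\gamma^0,\gamma^1)^2\leq\cE(\gamma)\leq320\int_0^\infty H(u)\,du\,.$$
Finally, if $f:M\to Z$ is Lipschitz, then by the Cauchy--Schwarz inequality
$$\E\,d_Z(f(\gamma^0),f(\gamma^1))\leq
\E\int_0^1\lip f(\gamma^\theta)\,|\dot\gamma^\theta|\,d\theta
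\leq\sqrt{160}\,\sigma\,\|\lip f\|_{L^2(\mu)}\,.$$
Since $\sqrt{160}<13$, the theorem follows. \qed

\section{Limits of manifolds}\label{limits}

\subsection{Smoothed metrics}
From now on $M\in\cR_K$. For probability measures $\nu,\nu'$ on $M$, let
$$W_1(\nu,\nu')=\sup_{f\in\Lip_1(M)}\Big|\int f\,d\nu-\int f\,d\nu'\Big|\,.$$
Since the diameter is at most one, it is enough to consider functions with $|f|\leq1$. For
$t\geq0$ define
$$d_t(x,y)=W_1(P_t\delta_x,P_t\delta_y)\,,\qquad M^t=(M,e^{-Kt}d_t,\mu)\,.$$
The eigenfunctions of $L$ separate points, so $d_t$ is a metric. We have $d_t\leq1$, and
$d_t\leq e^{Kt}d$ by (\ref{grad}). Thus $M^t$ is a compact element of $\chi$, and $M^0=M$.

\begin{lemma}\label{close}
For every $t>0$, we have $\dconc(M,M^t)\leq(\sqrt t+Kt)^{1/2}$.
\end{lemma}
\begin{proof}
We use the same parametrization for both spaces. Clearly $\Lip_1(M^t)\subset\Lip_1(M)$.
Conversely, let $f\in\Lip_1(M)$. Adding a constant, we may assume that $|f|\leq1$. By the
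definition of $d_t$, the function $e^{-Kt}P_tf$ is in $\Lip_1(M^t)$. Since
$(1-e^{-u})^2\leq u$ for $u\geq0$, the spectral theorem gives
\begin{equation}\label{l2}
\|f-P_tf\|_2^2\leq t\int|\nabla f|^2\,d\mu\,.
\end{equation}
Hence $\|f-e^{-Kt}P_tf\|_1\leq\sqrt t+Kt$. Now use Markov's inequality.
\end{proof}

\begin{lemma}\label{fixedtime}
For each fixed $t>0$, the family $\{M^t\mid M\in\cR_K\}$ is $\square$-precompact.
\end{lemma}
\begin{proof}
Let $\phi_1,\phi_2,\dots$ be an orthonormal basis of eigenfunctions of $-L$, with eigenvalues
$\lambda_1\leq\lambda_2\leq\dots$. Integrate (\ref{harnack}) at time $t/2$ over $y$. We get
$(P_{t/2}f(x))^2\leq C\|f\|_2^2$, where $C=\exp(e^{Kt}/t)$. That is,
$$\sum_ie^{-\lambda_it}\phi_i(x)^2=\|p_{t/2}(x,\cdot)\|_2^2\leq C\quad\mbox{for all }x\,.$$
Integration over $x$ shows that $e^{-\lambda_mt}\leq C/m$. Hence
$$\|p_t(x,\cdot)\|_2^2\leq C\,,\qquad
\sum_{i>m}e^{-2\lambda_it}\phi_i(x)^2\leq\frac{C^2}{m}\,.$$
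So all the functions $p_t(x,\cdot)$ lie within distance $C/\sqrt m$ of the ball of radius
$\sqrt C$ in an $m$-dimensional subspace of $L^2(\mu)$. Also,
$d_t(x,y)\leq\|p_t(x,\cdot)-p_t(y,\cdot)\|_2$. Therefore the number of sets of diameter $\e$
needed to cover $M^t$ is bounded in terms of $\e$, $t$ and $K$. The lemma follows from (F2).
\end{proof}

The next lemma is the point where $\cR_K$ differs from Example \ref{ideal}.

\begin{lemma}\label{cauchy}
Let $0<t\leq1$. Let $s=2^{-k}t$ for some integer $k\geq1$, or let $s=0$. Then
$$\square(M^s,M^t)\leq2\Big(320\,e^K\int_{s/8}^tH(u)\,du\Big)^{1/3}+Kt\,.$$
\end{lemma}
\begin{proof}
Let $\omega$ be the number in the parentheses, and let
$\ell(x)=W_1(P_s\delta_x,P_t\delta_x)$. If $s>0$, take $x$ and $\gamma$ from Proposition
\ref{curve}. Then $\ell(x)\leq\E\big(d(\gamma^0,\gamma^1)\mid x\big)$, so
$$\int\ell^2\,d\mu\leq\cE(\gamma)\leq\omega\,.$$
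Letting $k\to\infty$, we see that $\int\ell^2\,d\mu\leq\omega$ for $s=0$ as well. Thus the set
$A=\{\ell\leq\omega^{1/3}\}$ has measure at least $1-\omega^{1/3}$. For $x,y\in A$,
$$|e^{-Ks}d_s(x,y)-e^{-Kt}d_t(x,y)|\leq\ell(x)+\ell(y)+Kt\leq2\omega^{1/3}+Kt\,.$$
The lemma follows.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
Let $\{M_n\}\subset\cR_K$ and let $\Lambda=\{1,1/2,1/4,\dots\}$. By (\ref{budget}),
$$\int_0^1H_{M_n}(u)\,du\leq e^K/2\quad\mbox{for all }n\,.$$
By Lemma \ref{fixedtime} and a diagonal argument, we can pass to a subsequence such that for
every $t\in\Lambda$
\begin{itemize}
\item the spaces $M_n^t$ converge in the box metric to some $Y_t\in\chi$;
\item the limit $G(t)=\lim_{n\to\infty}\int_t^1H_{M_n}(u)\,du$ exists.
\end{itemize}
As $t$ decreases to zero in $\Lambda$, the numbers $G(t)$ increase to a limit
$G_0\leq e^K/2$. Let $s<t$ be in $\Lambda$. Apply Lemma \ref{cauchy} to $M_n$ and let
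$n\to\infty$. Since $G(s/8)\leq G_0$, we obtain
$$\square(Y_s,Y_t)\leq2\big(320\,e^K(G_0-G(t))\big)^{1/3}+Kt\,.$$
The right hand side does not depend on $s$, and it tends to zero with $t$. By (F1), the
spaces $Y_t$ converge in the box metric to some $Y\in\chi$ as $t\to0$. By Lemma \ref{close}
and (F1), for every $t\in\Lambda$
$$\limsup_{n\to\infty}\dconc(M_n,Y)\leq(\sqrt t+Kt)^{1/2}+\square(Y_t,Y)\,.$$
Letting $t\to0$, we conclude that $M_n$ concentrates to $Y$. \qed

\subsection{The proof of Theorem \ref{sampling}}
We continue with the subsequence above, and denote the measure of $M_n$ by $\mu_n$. Choose
$t_n\in\Lambda$ tending to zero so slowly that $X_n=M_n^{t_n}$ converges to $Y$ in the box
metric. Define
$$\rho_n(x,y)=e^{-Kt_n}\int\!\!\int d_{M_n}(x',y')\,p_{t_n}(x,x')\,p_{t_n}(y,y')\,
d\mu_n(x')\,d\mu_n(y')\,.$$
This function is symmetric, takes values in $[0,1]$ and satisfies the triangle inequality.
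By the definition of $d_t$, it is $1$-Lipschitz in each variable for the metric of $X_n$, and
$\rho_n\geq d_{X_n}$. Applying (\ref{l2}) to the distance function on $M_n\times M_n$, we get
\begin{equation}\label{kernel}
\|\rho_n-d_{M_n}\|_{L^2(\mu_n\times\mu_n)}\leq\sqrt{2t_n}+Kt_n\longrightarrow0\,.
\end{equation}

By (F3), we may regard all the $X_n$ and $Y$ as subspaces of a complete separable metric
space $Z$, with $\mu_n\to\mu_Y$ weakly. Extend $\rho_n$ to a function $Z\times Z\to[0,1]$
which is $1$-Lipschitz for the sum metric. Since $Z$ is separable, a subsequence converges
pointwise to a $1$-Lipschitz function $\rho$. Along this subsequence
$\rho_n(x_n,x_n')\to\rho(y,y')$ whenever $x_n\to y$ and $x_n'\to y'$.

As $\mu_Y$ has full support, every point of $Y$ is a limit of points of $X_n$. So the
restriction of $\rho$ to $Y\times Y$ is symmetric, satisfies the triangle inequality, and is
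at least $d_Y$.

Fix $r$. By Skorokhod's theorem, we can realize random points $(x_1^n,\dots,x_r^n)$ of law
$\mu_n^r$ and $(y_1,\dots,y_r)$ of law $\mu_Y^r$ so that $x_i^n\to y_i$ almost surely in $Z$.
Then $\rho_n(x_i^n,x_j^n)\to\rho(y_i,y_j)$ almost surely. By (\ref{kernel}), for $i\neq j$
the difference $d_{M_n}(x_i^n,x_j^n)-\rho_n(x_i^n,x_j^n)$ tends to zero in probability. Hence
the theorem follows. \qed

\section{The proof of Theorem \ref{box}}
Suppose that $\sup_{M\in\cF}\int_0^tH_M\to0$ as $t\to0$. By Lemma \ref{cauchy} with $s=0$, we
have $\sup_{M\in\cF}\square(M,M^t)\to0$. So by Lemma \ref{fixedtime} the family $\cF$ is
totally bounded, and by (F1) it is precompact.

Conversely, let $\cF$ be $\square$-precompact and let $\e>0$. By (F2), there is an $N$ such
that each $M\in\cF$ has a Borel partition $A_0,A_1,\dots,A_N$, in which $\mu(A_0)\leq\e$ and
the other parts have diameter at most $\e$. For $x$ in a part of positive measure, let
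$\nu_x$ be the normalized restriction of $\mu$ to that part. Then
$$\int\Ent(\nu_x)\,d\mu(x)=-\sum_{i=0}^N\mu(A_i)\log\mu(A_i)\leq\log(N+1)$$
and
$$\int\!\!\int d(x,y)^2\,d\nu_x(y)\,d\mu(x)\leq\e^2+\e\,.$$
Apply (\ref{evi}) with $\nu=\nu_x$ and integrate over $x$. For $t\leq1$ we obtain
$$2e^{-K}\int_0^tH_M(u)\,du\leq\e^2+\e+2t\log(N+1)\,.$$
The right hand side does not depend on $M$. Letting first $t\to0$ and then $\e\to0$
completes the proof. \qed

\end{document}
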